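# The Bloch–Kato conjecture at non-central critical values, in any rank and for the spin motives of GSp₆

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bloch–Kato Selmer group vanishes at the non-central critical twists of conjugate self-dual automorphic Galois representations of any dimension. We assume a large-image condition and a mild condition on either the weight or the ramification. No ordinarity or residual hypothesis is needed. As applications we obtain the rank part of the Bloch–Kato conjecture at non-central critical values for spin representations of $\mathrm{GSp}_6$ and for odd symmetric powers of modular forms.

## 1. Introduction

Fix a prime $p$ and an isomorphism $\overline{\mathbf Q}_p\simeq\mathbf C$. Let $\varepsilon$ be the cyclotomic character. For an irreducible geometric representation $V\neq\mathbf Q_p(1)$ of $G_F$, the rank part of the Bloch–Kato conjecture [BK] predicts
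$$\dim H^1_f(F,V^\vee(1))=\operatorname{ord}_{s=0}L(V,s).$$

Cauchi and Rodrigues Jacinto [CRJ] began the Euler system approach to this conjecture for the spin representations of $\mathrm{GSp}_6$, and Shah [Sh] proved the tame norm relations. That approach still needs an explicit reciprocity law. We prove the vanishing of the Selmer groups by a different method, which works in every rank.

### Results

Let $F$ be a CM field with maximal real subfield $F^+$. Let $\pi$ be a unitary, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbf A_F)$, and let $k\ge1$. Suppose that at each $\tau:F\to\mathbf C$ the parameter of $\pi$ is $\bigoplus_j(z/\bar z)^{a_{\tau,j}}$, where the *exponents* satisfy
$$a_{\tau,1},\dots,a_{\tau,n}\ \text{are distinct},\qquad a_{\tau,j}\in\tfrac{k+1}2+\mathbf Z,\qquad |a_{\tau,j}|\ge\tfrac{k+1}2.\tag{1.1}$$
Let $V$ be the $p$-adic representation with $L(V,s)=L(\pi,s+\frac{k+1}2)$. It has weight $-k-1$, and $V^c\simeq V^\vee(k+1)$. The inequality in (1.1) says exactly that $V$ is critical in Deligne's sense.

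The large-image hypotheses are:

* **(H1)** $V$ is irreducible, and the image of $G_F$ in $\mathrm{PGL}(V)$ has connected Zariski closure.
* **(H2)** There is $\sigma\in G_F$ such that $\varepsilon(\sigma)$ has infinite order, exactly one eigenvalue of $\sigma$ on $V$ (with multiplicity) is a root of unity, and no eigenvalue on $V(-1)$ is a root of unity.

We also need one of the following.

* **(L)** $F$ contains an imaginary quadratic field. At some finite place not split over $F^+$, the parameter of $\pi$ contains with odd multiplicity an irreducible conjugate self-dual representation, which is not the trivial character if $k=1$.
* **(G)** $n$ is even. For some $\tau$ there is $b\in\frac{k+1}2+\mathbf Z$ with $|b|\ge\frac{k+1}2$, different from all $a_{\tau,j}$, such that an odd number of the $a_{\tau,j}$ exceed $b$.

If $n$ is odd and $k\geq2$, every unramified inert place satisfies the local condition in (L).

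**Theorem A.** *Assume (H1), (H2), and either (L) or (G). Then*
$$H^1_f(F,V)=H^1_f(F,V^\vee(1))=0.$$

Both $L(V,0)$ and $L(V^\vee(1),0)$ are nonzero, by Jacquet–Shalika and the functional equation. So this is the conjecture for $V$ and for $V^\vee(1)$.

**Theorem B.** *Let $\Sigma$ be a cuspidal representation of $\mathrm{GSp}_6(\mathbf A_{\mathbf Q})$, cohomological of weight $\lambda=(\lambda_1\ge\lambda_2\ge\lambda_3\geq 0)$, which is a twist of Steinberg at some prime $\ell\ne p$. Assume that $|\lambda|=\sum\lambda_i$ is even or that $\lambda_3>0$. Let $V$ be a twist of the spin Galois representation of $\Sigma$ by a Dirichlet character and a power of $\varepsilon$, and let $w$ be its weight. If*
$$0<|w+1|<|\lambda_1-\lambda_2-\lambda_3|,$$
*then $H^1_f(\mathbf Q,V)=0$.*

The inequalities say that $V$ is critical and not central. For even $|\lambda|$ there is no central twist, so every critical value is covered. No hypothesis on the Galois image is needed. The Steinberg hypothesis is the one made in [KS] and [CRJ].

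**Corollary C.** *Let $\Sigma$ be as in Theorem B, with $|\lambda_1-\lambda_2-\lambda_3|\ge2$. Then its spin representation $V_\Sigma$ satisfies the weak Leopoldt conjecture over $\mathbf Q(\mu_{p^\infty})$. Moreover $\dim H^1_f(\mathbf Q,V_\Sigma(j))=4$ for all sufficiently large $j$, as Bloch and Kato predict.*

**Theorem D.** *Let $f$ be a non-CM newform of weight at least $3$, and let $m\ge3$ be odd. Suppose the image of its $p$-adic representation $V_f$ contains a conjugate of an open subgroup of $\mathrm{SL}_2(\mathbf Z_p)$, as it does for almost all $p$. Then $H^1_f(\mathbf Q,V)=0$ for every non-central critical twist $V$ of $\mathrm{Sym}^mV_f$ by a Dirichlet character and a power of $\varepsilon$.*

We do not treat central values, the formula for the leading term, or the non-vanishing of the classes of [CRJ].

### Previous results

Euler systems give such vanishing theorems in small rank. Examples are Kato's theorem for modular forms [Ka] and the theorems of Loeffler–Zerbes for $\mathrm{GSp}_4$ and $\mathrm{Sym}^3$ at ordinary primes [LZ].

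In arbitrary rank, two kinds of result were known:

* vanishing for adjoint representations, due in its strongest forms to Newton–Thorne [NT1] and A'Campo–Hevesi–Thorne–Whitmore [AHTW];
* vanishing at a nonzero central value, due to Liu–Tian–Xiao–Zhang–Zhu [LTXZZ], Peng [Pe] and Corato-Zanarella [Co].

To my knowledge, Theorem A is the first general result in arbitrary rank for non-central critical values of standard $L$-functions, and Theorem B, Corollary C and Theorem D for $m\ge5$ are new.

### Method

Because $V$ is critical, $R=V\oplus\mathbf Q_p(1)\oplus\dots\oplus\mathbf Q_p(k)$ has distinct Hodge–Tate weights. It is the parameter of a cohomological form, usually non-tempered, on a unitary group of signature $(n+k-1,1)$.

We raise the level of this form modulo high powers of $p$, at a split prime $v$ where Frobenius has an eigenvalue near $1$ on $V$. The affineness of the ordinary locus gives versions of Ihara's lemma and of Mazur's principle. These force a nonzero monodromy operator from $V$ to $\mathbf Q_p(1)$. We obtain a class for $V^\vee(1)$ ramified at $v$, and global reciprocity kills the Selmer group.

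Several ingredients have precedents:

* extensions from congruences, and the elimination of extensions between Tate twists, come from Ribet and Bellaïche–Chenevier [BC];
* classes ramified at one auxiliary prime are used as in Flach [Fl];
* Khare [Kh] used level lowering in place of patching;
* Boyer [Bo] and Yang [Ya] studied Mazur's principle and Ihara's lemma in higher rank;
* ultrafilters are used as in work of Scholze, Pan, Sweeting and [NT1].

We use the multiplicity formula for generic parameters of unitary groups [Mok, KMSW, CZ]. Like [KS], it rests on the endoscopic classification, whose last inputs are in the preprints [AGIKMS, HD].

## 2. Preliminaries

Frobenius elements are geometric. Coefficients lie in a finite extension $E/\mathbf Q_p$ with integers $O$. We enlarge $E$ when convenient, and assume it contains the square roots of all elements of $\mathbf Z_p^\times$. At places prime to $p$ we put $H^1_g=H^1$.

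The representation $V$ is de Rham, and at every finite place it is pure and compatible with local Langlands [BLGGT, §2.1; Ca]. We give $E(1)$ the Hodge number $-1$. The $\tau$-Hodge numbers of $V$ are then $-a_{\tau,j}-\frac{k+1}2$, and none lies in $[-k,-1]$.

**Lemma 2.1.** *For $V^\vee(1)$, the conditions $H^1_f$ and $H^1_g$ agree at every finite place. Also $\dim H^1_f(F,V)=\dim H^1_f(F,V^\vee(1))$.*

*Proof.* By purity, the Frobenius weights on the kernel of monodromy of $V$ are negative. Hence $H^0(F_w,V)=0$ for $w\nmid p$, and $D_{\rm cris}(V)^{\varphi=1}=0$ for $w\mid p$. Local duality [BK, §3] gives the first claim.

For each pair $\tau,\bar\tau$, exactly $n$ of the $2n$ Hodge numbers are negative. So the $p$-adic and archimedean terms in the Greenberg–Wiles formula cancel. ∎

Selmer groups inject under finite extensions of $F$. By quadratic base changes we may therefore assume that $F^+\ne\mathbf Q$ and that $F$ contains an imaginary quadratic field $K$. In case (L), we only adjoin a real quadratic field in which the relevant prime splits. In case (G), we choose $K$ so that $p$ splits in it.

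We treat the two cases together. Logically (L) comes first, since (G) uses it for $n=1$ in the next lemma.

**Lemma 2.2.** *In case (G) there are two conjugate self-dual Hecke characters whose exponents agree outside $\{\tau,\bar\tau\}$. At $\tau$, one has exponent $b$ and the other has exponent larger than all $a_{\tau,j}$. If $\eta$ is either of them, and $V'$ is the $p$-adic character of $\eta|\cdot|^{(k+1)/2}$, then:*

1. *$\pi\boxplus\eta$ satisfies (1.1);*
2. *at some inert place $w'\nmid p$ where $\pi$ is unramified, $\eta$ has order at least $3$ on the units;*
3. *no nonzero power of $V'$ is a product of powers of $\det V$ and $\varepsilon$;*
4. *$H^1_g(F,V'^\vee(1))=0$.*

*Proof.* Multiply a fixed conjugate self-dual character of sign $(-1)^{k+1}$ by $z\mapsto\nu(z/\bar z)$, where $\nu$ is an automorphic character of $\mathrm U(1)$. We may prescribe $\nu$ at finitely many non-split places, which gives (1) and (2).

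Take the exponent at a second archimedean place very large. Then the vector of exponents of $\eta$ is not proportional to that of $\det V$, which gives (3). Also the sum of the exponents over the embeddings extending a fixed embedding of $K$ is nonzero.

It follows that near $1$ in $(K\otimes\mathbf Q_p)^\times=\mathbf Q_p^\times\times\mathbf Q_p^\times$, class field theory identifies $V'$ with $x_1^Ax_2^B$, where $A\ne B$. It identifies $\varepsilon$ with a nonzero power of $x_1x_2$. So $V'$ satisfies (H2). It satisfies (L) at $w'$, and (4) follows from case (L) and Lemma 2.1. ∎

We choose between the two characters in §4. Put
$$\tilde\pi=\pi\ \ (\boxplus\,\eta),\qquad R=V\oplus E(1)\oplus\dots\oplus E(k)\ \ (\oplus\,V'),$$
where the bracketed terms are present only in case (G). Let $r=\dim R$ and $d=r-1$. We call the summands other than $V$ the *auxiliary characters*. Let $P_g$ be the characteristic polynomial of $g$ on $R$. Note that $R^c\simeq R^\vee(k+1)$.

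**Suppose from now on that $\kappa$ is a cocycle representing a nonzero class in $H^1_f(F,V)$.** We shall reach a contradiction.

**Lemma 2.3.** *There is $\sigma\in G_F$ such that:*

* *$\alpha=\varepsilon(\sigma)$ has infinite order;*
* *$1$ and $\alpha$ are simple eigenvalues of $\sigma$ on $R$, occurring on $V$ and $E(1)$ respectively;*
* *$\kappa(\sigma)\notin(\sigma-1)V$.*

*Proof.* Take a power of the element in (H2). In case (G), multiply it by an inertia element at $w'$ so that $V'(\sigma)\notin\{1,\alpha\}$. This gives the first two properties.

The Lie algebra of the image of $G_F$ in $\mathrm{GL}(R)$ is reductive, and $\det V$ has infinite order. So an open subgroup of the image has a central element acting on $V$ by a scalar other than $1$. Hence $H^1$ of the image with coefficients in $V$ vanishes.

The restriction of $\kappa$ to $\ker R$ is therefore a nonzero equivariant homomorphism, and its values span $V$. Multiplying $\sigma$ by a suitable element of $\ker R$ gives the last property. ∎

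Fix a complex conjugation $c$ and put $\bar\sigma=c\sigma c$. By duality, $\alpha^{k+1}$ and $\alpha^k$ are simple eigenvalues of $\bar\sigma$ on $R$, occurring on $V$ and $E(k)$ respectively.

## 3. An algebraic lemma

Let $G_R$ be the Zariski closure of the image of $G_F$ in $\mathrm{GL}(R)$. It is reductive. By (H1), it is the product of $G_R^\circ$ and its centre. Let $D$ be the product of a maximal torus and the centre. Weights will mean characters of $D$.

A Hodge–Tate cocharacter $h$ of $D^\circ$ separates the weights of $R$. In case (G), Lemma 2.2(3) shows that $G_R$ contains the $\mathbf G_m$ acting only on $V'$. We then modify $h$ by a rational cocharacter of this $\mathbf G_m$ so that its value on $V'$ is $-\frac12$. In both cases:

> $(*)$ $h$ separates the weights of $R$, and each weight of $V$ lies either above all the auxiliary characters or below all of them.

**Proposition 3.1.** *Let $\Gamma\to G_R$ be a group homomorphism with Zariski dense image. Let $B$ be a finite-dimensional algebra spanned by the image of a homomorphism $\Gamma\to B^\times$. Suppose that $R$ is a $B$-module and that $P_g(g)=0$ in $B$ for all $g\in\Gamma$.*

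*(a) Every simple $B$-module is a representation of $G_R$. It is either an auxiliary character or of **type $V$**, meaning that all its weights are weights of $V$. A simple module of type $V$ having the largest or the smallest $\tau$-Hodge number of $V$ is isomorphic to $V$.*

*(b) Let $\sigma\in\Gamma$ lift the element of Lemma 2.3, and let $e\in B$ project onto its $1$-eigenspace. Let $N$ lie in the radical of $B$, with $(\sigma-\alpha)N=0$. Assume:*

1. *$\mathrm{Ext}^1_B(M',E(1))=0$ for every auxiliary character $M'$;*
2. *there is a $B$-module $M$ with $V$ as a constituent such that $Nb=0$ implies $ebM=0$, for $b\in B$.*

*Then there is an extension $0\to E(1)\to\mathcal E\to V\to0$ of $B$-modules on which $N\neq0$.*

*Proof.* Let $\mathcal G$ be the Zariski closure of $\Gamma$ in $B^\times$. The identity $P_g(g)=0$ holds on $\mathcal G$, so the kernel $\mathcal U$ of $\mathcal G\to G_R$ is unipotent. Choose a Levi decomposition $\mathcal G=\mathcal U\rtimes G_R$. For (b), choose it and $D$ so that $D$ contains the semisimple part of $\sigma$.

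Let $\mathfrak u=\operatorname{Lie}\mathcal U$, let $\mathfrak n$ be the non-unital algebra it generates, and let $B_0$ be the span of $G_R$. Then $B=B_0\oplus J$, where $J=\mathfrak nB_0$ is the radical.

(a) By the identity $P_g(g)=0$, a weight of $B$ agrees with some weight of $R$ on each component of $D$. The weights of $R$ are distinct on $D^\circ$, so it is the same weight on every component.

The weights of a simple module are congruent modulo the root lattice. An irreducible $G_R^\circ$-module whose weights are congruent to a character of $G_R^\circ$ has that character as a weight. So an auxiliary character is not congruent to any other weight of $R$. This gives the dichotomy. The last assertion follows from highest weight theory.

(b) Let $e_0,e_1,e_V$ be the central idempotents of $B_0$ for the modules of type $V$, for $E(1)$, and for $V$. Let $e_\mu$ be the idempotent of a weight $\mu$. We first show that
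$$e_0Je_0=0.\tag{3.1}$$

Suppose $u\in\mathcal U$ centralizes $D^\circ$, and let $t\in D^\circ$ have distinct eigenvalues on $R$. Then $P_{tu}=P_t$ is separable, so $tu$ is semisimple and $u=1$. Thus $\mathfrak u$ has no zero weight for $D^\circ$, and hence no weight in the root lattice. In particular $e_0\mathfrak ue_0=0$. By $(*)$ we also get $\mathfrak u=\mathfrak u_{<0}\oplus\mathfrak u_{>0}$ for the grading by $h$.

Let $\mu$ be a weight of $V$ above the auxiliary characters. Every higher weight of $R$ is a weight of $V$, so $\mathfrak u_{>0}e_\mu=0$. By Poincaré–Birkhoff–Witt, $\mathfrak ne_\mu$ is spanned by nonempty monomials in $\mathfrak u_{<0}$ times $e_\mu$. Hence $e_\mu\mathfrak ne_\mu=0$. The same argument with the signs reversed applies to a weight below the auxiliary characters.

Under conjugation, $e_0\mathfrak ne_0$ is a $G_R^\circ$-module with weights in the root lattice. Its zero weight space is $\bigoplus_\mu e_\mu\mathfrak ne_\mu=0$, so the module is zero. This proves (3.1).

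By (1), $e_1J(1-e_0)\subset J^2$. Nakayama's lemma gives $e_1J=e_1Je_0B$, and then (3.1) gives $e_1J^2e_0=0$.

Since $\alpha$ is a simple eigenvalue on $R$, we have $N=e_1N$. Since $ee_VM\ne0$, assumption (2) gives $Ne_V\ne0$. Therefore $N$ acts nontrivially on
$$Be_V\big/\big(J^2e_V+(1-e_1)Je_V\big).$$
This is an extension of a sum of copies of $V$ by a sum of copies of $E(1)$. A suitable pullback and pushout is the required $\mathcal E$. ∎

## 4. An automorphic representation with parameter $R$

Fix an embedding $\tau_0$, and let $a_0$ be the largest exponent of $\pi$ at $\tau_0$. Let $[k]=\boxplus_{j=1}^k|\cdot|^{(k+1)/2-j}$. Fix a conjugate self-dual Hecke character $\chi$ of sign $(-1)^{r-k}$. For a discrete series of $\mathrm U(r-1,1)$, call the $\mathrm U(1)$-entry of its Harish-Chandra parameter *distinguished*.

**Proposition 4.1.** *There are a hermitian space $W$ of dimension $r$, of signature $(r-1,1)$ at $\tau_0$ and definite at the other real places, and an automorphic representation $\Pi$ of $\mathrm U(W)$, such that:*

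1. *at almost all split places, $\Pi^\vee$ has the Satake parameter of $(\tilde\pi\boxplus[k])\otimes\chi$;*
2. *$\Pi^\vee_\infty$ is a discrete series with the corresponding infinitesimal character, and its distinguished entry comes from $a_0$;*
3. *if $k=1$ and $\Pi'_\infty\otimes\Pi_f^\vee$ is automorphic, then $\Pi'_\infty$ is a discrete series whose distinguished entry does not come from $[1]$.*

*Proof.* We recall the multiplicity formula [Mok; KMSW; CZ, §2]. Let $\phi=\boxplus\phi_j$ be a sum of distinct conjugate self-dual cuspidal representations of sign $(-1)^{\dim\phi-1}$. At a place $u$ of $F^+$, the members of the packet of $\phi_u$ on all hermitian spaces correspond to the characters $\zeta_u$ of a component group.

For non-split $u$, this group is the $\mathbf F_2$-vector space on the irreducible conjugate self-dual constituents of $\phi_u$ of that sign. Let $z_j$ be the sum of those occurring in $\phi_j$, with multiplicity. A family $(\zeta_u)$, almost all trivial, comes from a global hermitian space and a discrete automorphic representation if and only if
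$$\operatorname{sgn}(\phi_j):=\prod_u\zeta_u(z_j)=1\quad\text{for all }j.$$
At a real place, a discrete series of some $\mathrm U(a,b)$ is a division of the exponents into two classes. The value of $\zeta_u$ on the $i$-th largest exponent is $(-1)^i$ on one class and $-(-1)^i$ on the other.

*The parameter.* If $k=1$, take $\phi=(\tilde\pi\boxplus1)\otimes\chi$ and put all exponents in the first class. If $k\ge2$, take $\phi=\tilde\pi\otimes\chi_1$, with $\chi_1$ conjugate self-dual of sign $(-1)^r$, and divide the exponents according to their sign in $\tilde\pi$. In both cases, then change the class of $a_0$ at $\tau_0$. Start with $\zeta_u=1$ at all finite places. We suppress the twist when naming summands.

*The signs in case (L).* Use the place given by (L). If $k=1$, first correct $\operatorname{sgn}(1)$ by changing $\zeta_u$ on the trivial character. Then correct $\operatorname{sgn}(\pi)$ by changing $\zeta_u$ on the given constituent.

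*The signs in case (G).* Passing from one character of Lemma 2.2 to the other shifts the position of an odd number of exponents of $\pi$ by one. So one of the two choices gives $\operatorname{sgn}(\pi)=1$. Fix it. Correct $\operatorname{sgn}(\eta)$ at $w'$, where $\eta$ is the only ramified constituent. If $k=1$, correct $\operatorname{sgn}(1)$ at $w'$ too. This does not affect $\operatorname{sgn}(\pi)$, because $n$ is even and so the trivial character has even multiplicity in $\pi_{w'}$.

We obtain a discrete automorphic representation $\Pi_0$. If $k=1$, take $\Pi^\vee=\Pi_0$. Assertion (3) holds because making the exponent of $[1]$ distinguished would change $\operatorname{sgn}(1)$.

*The theta lift for $k\ge2$.* The representation $\Pi_0$ is tempered, hence cuspidal. We lift it to a space $W$ of dimension $r$, using the splitting characters $\chi_1$ and $\chi$.

At the real places, (1.1) is the regularity condition of [Li1]. The local lifts to the required signatures are therefore nonzero, and are the discrete series in (2). See also [Ic, §4] for the formula. The overall sign of the form at each real place can be corrected by rescaling $W$.

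At a split finite place the lift is nonzero. At a non-split finite place it is nonzero on at least one of the two spaces of dimension $r$. At an unramified inert place it is nonzero on both. Indeed, by [AG, Theorem 4.1], both first occurrence indices are then at most $r-k+2$ for even $k$, and at most $r-k+3$ for odd $k$. So we can choose a global $W$ on which all local lifts are nonzero.

The Rallis inner product formula [Li2; GQT, §11] expresses the norm of the global lift as a nonzero multiple of $L(\tilde\pi,\frac{k+1}2)$ times local integrals. This $L$-value is an absolutely convergent Euler product. The local integrals are nonzero when the local lifts are, by [GQT, §11] at finite places and [Ic, Proposition 1.2] at real places.

Hence the global lift is nonzero. Let $\Pi^\vee$ be an irreducible summand. The unramified theta correspondence gives (1). ∎

## 5. The Shimura variety at a split prime

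Let $X/F$ be the Shimura variety of $\mathrm U(W)$ at a neat level where $\Pi_f$ has invariants. It is smooth and projective of dimension $d$. We normalize the Shimura datum so that $W\otimes_{F,\tau_0}\mathbf C$ has one line of type $(-1,1)$ and is otherwise of type $(0,0)$.

Let $\xi$ be the algebraic representation with the infinitesimal character of $\Pi_\infty^\vee$. Let $\psi$ be the $p$-adic character of $\chi|\cdot|^{-(r+k)/2}$. Let $L$ be an $O$-lattice in the local system attached to $\xi$, twisted by $\psi^{-1}$. All cohomology is geometric, with coefficients in $L$ unless stated otherwise. By Deligne, $H^j(X)\otimes E$ is pure of weight $j-d-k-1$.

Let $H^j_\Pi$ be the $\Pi_f$-isotypic part of $H^j(X)\otimes E$, and let $f:H^d(X)\to H^d_\Pi$ be the projection. Choose an integral Hecke operator $T_0$ acting on $H^*(X)\otimes E$ as a nonzero multiple of the projector onto $H^*_\Pi$.

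Let $S$ consist of all places above a finite set of rational primes. We take it large enough to contain the places above $p$, the support of $T_0$, and all ramification of $F$ and of the data. A place $v\notin S$ is *good* if it has degree one over $\mathbf Q$. Its residue characteristic $q$ then splits in $K$.

### Hecke operators

Let $v$ be good. Hyperspecial level at $v$ corresponds to lattices $\Lambda\subset W\otimes_FF_v=\mathbf Q_q^r$. Let $Y$ be the variety whose level corresponds to pairs $\Lambda\subset\Lambda'$ of index $q$. It has two projections $\mathrm{pr}_1,\mathrm{pr}_2:Y\to X$.

Let $T_j$ be the sum over lattices between $\Lambda$ and $q^{-1}\Lambda$ containing $\Lambda$ with index $q^j$. On $Y$, let
$$U(\Lambda\subset\Lambda')=\sum_{\Lambda''/\Lambda\ \text{cyclic}}(\Lambda'\subset\Lambda'').$$
To account for the twist in $L$, we multiply any operator that enlarges lattices by index $q^a$ by $\psi(\mathrm{Frob}_v)^{-a}$. Put
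$$P(x)=\sum_{j=0}^r(-1)^jq^{j(j-1)/2}\,T_j\,x^{r-j},$$
where the coefficient of $x^r$ is $1$. On $H^*_\Pi$ this is the characteristic polynomial of $\mathrm{Frob}_v$ on $R$, by Proposition 4.1(1).

By Bernstein's theorem, $\mathcal Z=O[T_1,\dots,T_r]$ also acts at level $Y$, through the centre of the parahoric Hecke algebra. The maps $U$, $\mathrm{pr}_i^*$ and $\mathrm{pr}_{i*}$ are $\mathcal Z$-linear.

Write $\doteq$ for equality up to a power of $q$. Write $\operatorname{Res}(a/P)$ for the coefficient of $x^{\deg P-1}$ in $a\bmod P$.

**Lemma 5.1.** *Write $\frac{P(x)-P(y)}{x-y}=\sum_l a_l(x)a'_l(y)$. Then $P(U)=0$, and for $a\in\mathcal Z[x]$,*
$$(q-1)\,\mathrm{pr}_{1*}\,a(U)\,\mathrm{pr}_2^*\doteq\operatorname{Res}\frac{a(x)P(qx)}{P(x)},\tag{5.1}$$
$$(q-1)\sum_la_l(U)\,\mathrm{pr}_2^*\,\mathrm{pr}_{1*}\,a'_l(U)\doteq P(qU).\tag{5.2}$$

*Proof.* These are identities between Hecke operators, so we may check them on generic unramified principal series. Let $x_1,\dots,x_r$ be the roots of $P$.

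The operator $\mathrm{pr}_{1*}U^m\mathrm{pr}_2^*$ is the sum over lattices with cyclic quotient of order $q^{m+1}$. By Macdonald's formula [Ma, III.2 and V.3], its eigenvalue is
$$\sum_ix_i^{m+1}\prod_{j\ne i}\frac{x_i-x_j/q}{x_i-x_j}=\frac{q^{1-r}}{q-1}\sum_i\frac{x_i^mP(qx_i)}{P'(x_i)}.$$
This is (5.1).

The parahoric invariants have dimension $r$. The formula therefore shows that $U$ has characteristic polynomial $P$ on them, and that the image of the spherical vector under $\mathrm{pr}_2^*$ is cyclic for $U$. Now (5.2) follows from (5.1), because $\sum_la_l\operatorname{Res}(a'_lg/P)\equiv g\bmod P$ for every polynomial $g$. ∎

### Integral models

We use the following standard facts [RSZ, §§3–4; HT, III.4; TY, §3]. Take the CM type induced from $K$. Then the product of $X$ with a finite étale $F$-scheme is a moduli space of pairs $(A_0,A)$ of abelian varieties, and $W=\mathrm{Hom}_F(H_1(A_0),H_1(A))$. The finite factor is a torsor under a finite abelian group, and we divide the integral models by this group.

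* At $v$, the variety $X$ has a smooth projective model, with special fibre $X_s$. It carries the one-dimensional $q$-divisible group $\mathbb X=\mathrm{Hom}(A_0[v^\infty],A[v^\infty])$ of height $r$. Hecke operators at $v$ act through quasi-isogenies of $\mathbb X$.
* At the primes above $q$ other than $v,\bar v$, the $q$-divisible group of $A$ is étale or multiplicative. Consequently the Frobenius isogeny of $\mathbb X$ induces the Frobenius of $X_s$, compatibly with $L$.
* The dense locus $X^o\subset X_s$ where $\mathbb X$ is ordinary is the non-vanishing locus of the Hasse invariant of $A$. The Hodge bundle is ample, so $X^o$ is **affine**.
* $Y$ has a strictly semistable model classifying isogenies $\mathbb X\to\mathbb X'$ of degree $q$. Its special fibre is $Y_s=Y_0\cup Y_1$, with $Y_0$ and $Y_1$ smooth. Here $Y_0$ is the locus where the isogeny is Frobenius, and $\mathrm{pr}_1:Y_0\simeq X_s$. The intersection $Z=Y_0\cap Y_1$ is $X_s\setminus X^o$.
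* Hecke correspondences extend to finite correspondences on these models, by means of Drinfeld level structures.
* $Y$ has good reduction outside $S\cup\{v,\bar v\}$.

Artin vanishing, applied to $L$ and to its reduction modulo a uniformizer, gives
$$H^j_c(X^o)=0\ \text{ for } j<d,\qquad H^d_c(X^o)\ \text{is torsion-free}.\tag{5.3}$$

Let $\Phi$ be a Frobenius element at $v$. Inertia acts on $H^*(Y)$ through $\mathbf Z_p(1)$. Let $t$ be an inertia element mapping to a generator, and put $N=t-1$. Then $N^2=0$ and $N\Phi=q\Phi N$.

Let $\mathbb T$ be the polynomial $O$-algebra on $T_0$, $U$, the $T_j$ at $v$, and the $T_j$ at the good places prime to $q$.

**Lemma 5.2.** *There are exact sequences of $\mathbb T[\Phi]$-modules*
$$H^{j-2}(Z)(-1)\to H^j(Y_s)\xrightarrow{\rm sp}H^j(Y)\xrightarrow{\rm res}H^{j-1}(Z)(-1)\to H^{j+1}(Y_s),$$
$$H^{j-1}(Y_1)\to H^j_c(X^o)\xrightarrow{\gamma}H^j(Y_s)\to H^j(Y_1),$$
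$$H^{j-1}(Y_0)\to H^{j-1}(Z)\xrightarrow{\delta}H^j_c(X^o)\to H^j(Y_0).$$
*If $t$ is used to trivialize the Tate twist, then $N=\pm\,\mathrm{sp}\circ\gamma\circ\delta\circ\mathrm{res}$. Moreover:*

1. *$U=\Phi$ on $H^*(Y_0)$, $H_c^*(X^o)$ and $H^*(Z)$. Hence $(\Phi-U)N=0$ on $H^*(Y)$, and $P(\Phi)=0$ on $H^*(X)$.*
2. *Put $P_1(x)=\frac{P(x)-P(\Phi)}{x-\Phi}$. There is a map $\mathrm{tr}:H^*(Y_1)\to H^*(X)$, commuting with $\Phi$ and with the generators of $\mathbb T$ other than $U$, such that Lemma 5.1 holds for $H^*(Y_1)$ with $(P_1,\mathrm{tr})$ in place of $(P,\mathrm{pr}_{1*})$.*

*Proof.* *Step 1: the ordinary locus.* Lift an ordinary point to characteristic zero. The connected part of $\mathbb X$ defines a line $\mathfrak l$ in the rational Tate module. The reduction of the point given by a lattice $\Lambda$ depends only on the graded lattice $(\Lambda\cap\mathfrak l,\ \Lambda/\Lambda\cap\mathfrak l)$.

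Let $C$ be the free $O$-module on graded lattices. Let $C_0\oplus C_1$ be the free module on graded pairs of index $q$, where the two lattices differ in the first component for $C_0$ and in the second for $C_1$. These are the Jacquet modules of the free modules on lattices and on pairs. They correspond to the ordinary loci of $X_s$, $Y_0$ and $Y_1$.

A $(\mathrm{GL}_1\times\mathrm{GL}_{r-1})(\mathbf Q_q)$-linear map between these modules defines a finite correspondence between the perfections of the ordinary loci, compatibly with $L$ and with composition. Its closure is finite, since a one-dimensional $q$-divisible group over $\overline{\mathbf F}_q$ has finitely many subgroups of each order.

On each of the smooth varieties $X_s,Y_0,Y_1$, the sheaf $L$ is the direct image of its restriction to the ordinary locus. So these correspondences act on their cohomology. We regard all correspondences as supported on the space of quasi-isogenies. Identities between them can then be checked on ordinary stalks.

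If $\Lambda''/\Lambda$ is cyclic, multiplication by $q$ identifies $\Lambda''/\Lambda'$ with $\Lambda'/\Lambda$. Hence $U$ preserves $C_1$. For a pair in $C_0$, exactly one term of $U$ lies in $C_0$, namely its Frobenius image. So $U=\Phi$ modulo $C_1$. Counting lattices shows that on $C_1$ the operator $U$ is $q$ times the analogous operator for $\mathrm{GL}_{r-1}$.

The algebra $\mathcal Z$ acts on the Jacquet modules through the Satake homomorphism
$$T_j\mapsto\Phi T^\flat_{j-1}+q^jT_j^\flat,$$
where $\flat$ refers to $\mathrm{GL}_{r-1}$. Thus it preserves $C_1$, and $P(x)=(x-\Phi)\,q^{r-1}P^\flat(x/q)$. Lemma 5.1 for $\mathrm{GL}_{r-1}$ now gives (2), with $\mathrm{tr}=\mathrm{pr}^\flat_{1*}$.

*Step 2: nearby cycles.* Work modulo $p^m$ and pass to the limit. We have $R^0\Psi L=L_{Y_s}$ and $R^1\Psi L=L_Z(-1)$, and inertia acts trivially on both. So $t-1$ factors through a morphism $R^1\Psi L[-1]\to R^0\Psi L$. The factorization is unique, because negative Ext groups between sheaves vanish.

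By the Picard–Lefschetz formula for the local equation $xy=q$ [SGA7, XV], this morphism is, up to sign, the class of
$$0\to L_{Y_s}\to L_{Y_0}\oplus L_{Y_1}\to L_Z\to0.\tag{5.4}$$
This can be checked locally, since the class is a section of $\mathcal Ext^1(L_Z,L_{Y_s})$ and $\mathcal Hom(L_Z,L_{Y_s})=0$.

A Hecke correspondence $(c_1,c_2)$ gives a morphism $c_{1*}c_2^*R\Psi L\to R\Psi L$ commuting with $t$. The functor $c_{1*}c_2^*$ is exact. By the same uniqueness, the induced maps on $R^0\Psi$ and $R^1\Psi$ are compatible with the class of (5.4). They therefore extend to its middle term.

That extension is determined by its restriction to the ordinary locus, so it is the correspondence of Step 1. In particular it preserves $L_{Y_0}$, on which $U=\Phi$.

Let $j:X^o\to Y_s$ be the inclusion. Then $j_!L=L_{Y_s}\cap L_{Y_0}$, with $L_{Y_s}/j_!L=L_{Y_1}$ and $L_{Y_0}/j_!L=L_Z$. This gives the three equivariant sequences, the formula for $N$, and (1). ∎

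The relation $P(\Phi)=0$ holds at any level prime to $q$. By Chebotarev, $P_g(g)=0$ on $H^*_\Pi$ for all $g\in G_F$. So Proposition 3.1(a) applies to the algebra generated by $G_F$ on $R\oplus H^*_\Pi$.

**Lemma 5.3.** *$V$ is a constituent of $H^d_\Pi$. Constituents of type $V$ occur in $H^j_\Pi$ only for $j=d$. The character $E(1)$ does not occur for $j\le d$, and $E(k)$ does not occur for $j\ge d$.*

*Proof.* We use Matsushima's formula and the Hodge–Tate comparison [HT, III.2]. Suppose $\Pi'_\infty\otimes\Pi_f^\vee$ is automorphic, where $\Pi'_\infty$ is a discrete series whose distinguished entry comes from the exponent $a$. Then it contributes the $\tau_0$-Hodge number $-a-\frac{k+1}2$ to $H^d_\Pi$. Taking $a=a_0$ and applying Proposition 3.1(a) shows that $V$ occurs.

By purity, constituents of type $V$ occur only in degree $d$. Likewise $E(1)$ occurs only in degree $d+k-1$, and $E(k)$ only in degree $d-k+1$. This settles $k\ge2$. For $k=1$, Proposition 4.1(3) shows that the Hodge number $-1$ does not occur. ∎

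**Lemma 5.4.** *Let $w\mid p$. The representation $H^d(Y)\otimes E$ becomes semistable over a finite extension of $F_w$, with Hodge numbers in a bounded interval. The extension and the interval are independent of $v$.*

*Proof.* The abelian varieties $A$ have potentially good reduction, because $W$ is definite at some real place. By de Jong's theorem, a fixed alteration of the moduli space has a projective semistable model, over a finite extension of $F_w$, to which $A_0$ and $A$ extend.

Since $q\ne p$, the pullback of $Y$ extends to a finite étale cover of this model. Up to a fixed twist, $H^d(Y)\otimes E$ embeds in the cohomology of a fixed fibre product of copies of $A_0$ and $A$ over this cover. Tsuji's semistable comparison theorem gives the result. ∎

## 6. Non-vanishing of the monodromy

By Chebotarev, choose good places $v_i$ whose Frobenius elements $\Phi_i$ converge to $\sigma$ in $G_{F,S}$. Then $q_i^{-1}\to\alpha$. The objects of §5 now depend on $i$, and we often omit this index. At $\bar v_i$ we use $\bar\Phi_i=c\Phi_ic$, $\bar t_i=ct_ic$ and $\bar N_i=\bar t_i-1$.

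Fix a nonprincipal ultrafilter on the indices. Limits and "almost all $i$" refer to it. For elements $z_i$ of $O$-modules $M_i$, write $z_i\to0$ if for each $m$ we have $z_i\in p^mM_i$ for almost all $i$.

By Hensel's lemma, for large $i$ the polynomial $P_{\Phi_i}$ has simple roots $\alpha_i\to\alpha$ and $\beta_i\to1$. Let $\theta_i:\mathbb T\to O$ be the eigensystem of $H^*_\Pi$, extended by $U\mapsto\alpha_i$. Put
$$H_i=H^d(Y)/\text{torsion},\qquad Q_i=H_i/(\ker\theta_i)H_i,\qquad b_i(x)=\frac{P_{\Phi_i}(x)}{x-\alpha_i}.$$
Since $P(U)=0$, we get a $G_F$-equivariant map
$$\varphi_i=f\circ\mathrm{pr}_{1*}\circ b_i(U):Q_i\to H^d_\Pi,$$
with image in a fixed lattice. Let $e$ be the projector of $H^d_\Pi$ onto the $1$-eigenspace of $\sigma$.

**Proposition 6.1.**

1. *If $y_i\in Q_i$ and $N_iy_i\to0$, then $e\,\varphi_i(y_i)\to0$.*
2. *If $x\in H^d(X)$ and $b_i(U)\mathrm{pr}_2^*x\to0$ in $H_i$, then $ef(x)=0$.*

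*Proof.* For $a\in\{1,\alpha\}$, call a sequence $s_i\in\mathbb T[\Phi]$ an *$a$-unit* if $\lim\theta_i(s_i)(a)\ne0$. Call a sequence of modules *$a$-null* if it is killed by an $a$-unit. This property passes to subquotients and extensions. A sequence $M_i$ is $\alpha$-null if and only if $M_i(-1)$ is $1$-null.

We record four facts.

* (i) $H^*_c(X^o)$ is $1$-null and $H^*(Z)(-1)$ is $\alpha$-null. They are killed by $\Phi-U$ and $\Phi-qU$ respectively.
* (ii) $H^*(Y_1)$ is $\alpha$-null. It is killed by $P_1(U)$, whose limiting value is $P_\sigma'(\alpha)\ne0$.
* (iii) $H^j(Y_0)=H^j(X)$ is $\alpha$-null for $j\le d$, and $1$-null for $j=d+1$. Indeed, it is killed by the product of a fixed power of $p$, the operator $T_0$, and the characteristic polynomial of $\Phi_i$ on $H^j_\Pi$ evaluated at $\Phi$. Apply Lemma 5.3.
* (iv) $P_1(qU)$ is a $1$-unit, with limiting value $P'_\sigma(1)\ne0$. By (5.2) for $Y_1$, it maps $H^j(Y_1)$ into $\mathbb T[\Phi]\mathrm{pr}_2^*H^j(X)$.

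By (i), (iii) and (iv), $H^{d+1}(Y_s)$ is $1$-null. So the cokernel of $\mathrm{res}$ in degree $d$ is $1$-null, and becomes $\alpha$-null when the twist is removed. By (i)–(iii), the kernels and cokernels of $\delta$, $\gamma$ and $\mathrm{sp}$ in degree $d$ are $\alpha$-null. Hence there is an $\alpha$-unit $s_0$ with
$$s_0H^d(Y)\subset NH^d(Y).\tag{6.1}$$

Suppose $Ny$ is torsion. Then a fixed $\alpha$-unit sends $\delta(\mathrm{res}\,y)$ to a torsion element of $H^d_c(X^o)$, which is zero by (5.3). Since $\ker\delta$ is $\alpha$-null, there is a $1$-unit $s_1$ such that
$$Ny\ \text{torsion}\ \Longrightarrow\ s_1y\in\mathrm{sp}\,H^d(Y_s).\tag{6.2}$$
By (i) and (iv), we may multiply $s_1$ by a further $1$-unit so that
$$Ny\ \text{torsion}\ \Longrightarrow\ s_1y\in\mathbb T[\Phi]\,\mathrm{pr}_2^*H^d(X).\tag{6.3}$$
By (5.3), $H^{d-2}(Z)$ is a quotient of $H^{d-2}(Y_0)$, so it is $\alpha$-null. We may therefore also assume that $s_1$ kills $\ker(\mathrm{sp})$ in degree $d$.

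Let $e^{(i)}$ be the projector of $H^d_\Pi$ onto the $\beta_i$-eigenspace of $\Phi_i$. Then $e^{(i)}\to e$.

*Proof of (1).* By (5.1),
$$(q-1)\,\varphi_i\,\mathrm{pr}_2^*\doteq P_{\Phi_i}(q\alpha_i)\,f,\qquad P_{\Phi_i}(q\alpha_i)\to P_\sigma(1)=0.\tag{6.4}$$
Note that $q-1$ has a nonzero limit.

Fix $m$ and put $I=\ker\theta_i+(p^m)$. For almost all $i$, a lift $y\in H^d(Y)$ of $y_i$ satisfies $Ny\in IH^d(Y)+\text{torsion}$. We have $s_0N=Ns_2$, where $s_2(\Phi)=s_0(\Phi/q)$ is a $1$-unit. By (6.1), there is $y'\in IH^d(Y)$ such that $N(s_2y-y')$ is torsion.

By (6.3), $s_1(s_2y-y')\in\mathbb T[\Phi]\mathrm{pr}_2^*H^d(X)$. Apply $e^{(i)}\varphi_i$ and use (6.4). We find that the limit of
$$\theta_i(s_1s_2)(\beta_i)\cdot e^{(i)}\varphi_i(y_i)$$
lies in $p^m$ times a fixed lattice. The scalar has a nonzero limit and $m$ is arbitrary. This proves (1).

*Proof of (2).* Define $\lambda_i:H^d(Y_s)\to H^d_\Pi$ by restricting to $Y_1$ and applying $e^{(i)}f\circ\mathrm{tr}\circ b_i(U)$. Its image lies in a fixed lattice, and $\lambda_i(sy)=\theta_i(s)(\beta_i)\lambda_i(y)$.

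On the image of $e^{(i)}$, the polynomial $P_1$ becomes $P_{\Phi_i}(x)/(x-\beta_i)$. So (5.1) for $Y_1$ gives
$$(q-1)\,\lambda_i\,\mathrm{pr}_2^*\doteq(\alpha_i-\beta_i)\,P_1(q\alpha_i)\,e^{(i)}f.$$
The scalar on the right tends to $(\alpha-1)P'_\sigma(1)\ne0$. Also $b_i(\alpha_i)\to P_\sigma'(\alpha)\neq0$. Put $x_i=b_i(U)\mathrm{pr}_2^*x\in H^d(Y_s)$. Then $\lim\lambda_i(x_i)$ is a nonzero multiple of $ef(x)$.

Fix $m$. For almost all $i$ we have $\mathrm{sp}(x_i)=p^my+\text{torsion}$ for some $y$. Since $N\circ\mathrm{sp}=0$, the class $Ny$ is torsion. By (6.2), $s_1y=\mathrm{sp}(y')$ for some $y'$. Then $s_1(s_1x_i-p^my')$ is torsion. Applying $\lambda_i$ and letting $m$ grow gives $\lim\lambda_i(x_i)=0$. ∎

### The conjugate place

Put $L'=L^\vee(r+k)$. This is a lattice in the local system of $\xi^\vee$ twisted by $(\psi^c)^{-1}$. Poincaré duality pairs $H^j(-,L)$ with $H^{2d-j}(-,L')$, with values in $O(k+1)$. The pairing is perfect modulo torsion.

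Duality of lattices sends a pair $\Lambda\subset\Lambda'$ at $v$ to the pair $\Lambda'^\vee\subset\Lambda^\vee$ at $\bar v$. It identifies $Y$ with the analogous variety for $\bar v$, exchanging the two projections. The transposes of $U$ and $T_j$ at $v$ are $U$ and $T_j$ at $\bar v$. The transpose of $\mathrm{pr}_{1*}$ is, up to a unit, the map $\mathrm{pr}_2^*$ for $\bar v$.

Proposition 6.1 therefore also holds for $(L',\Pi^\vee,\bar v_i,\bar\sigma)$, with the same Hecke polynomials. The only point to check is (iii). By duality it asks that $\bar\sigma$ have no eigenvalue $\alpha^k$ on $H^j_\Pi$ for $j\ge d$, and no eigenvalue $\alpha^{k+1}$ on $H^{d-1}_\Pi$. Both follow from Lemma 5.3.

**Corollary 6.2.** *Let $M\subset H^d_\Pi$ be the $G_F$-submodule spanned by all limits $\lim\varphi_i(y_i)$ with $y_i\in Q_i$. Then $V$ is a constituent of $M$.*

*Proof.* Let $x\in H^d(X,L')$ be a $\Pi_f^\vee$-isotypic class orthogonal to $M$. By Poincaré duality, $b_i(U)\mathrm{pr}_2^*x\to0$, where the operators are those at $\bar v_i$. By Proposition 6.1(2), $x$ has no component in the $1$-eigenspace of $\bar\sigma$.

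So $V^\vee(k+1)\simeq V^c$ is not a constituent of $M^\perp\simeq(H^d_\Pi/M)^\vee(k+1)$. Thus $V$ is not a constituent of $H^d_\Pi/M$. Now use Lemma 5.3. ∎

Finally, apply Lemma 5.2(1) at $v_i$, and transpose the same statement at $\bar v_i$ for $L'$. On $Q_i$ this gives
$$(\Phi_i-\alpha_i)N_i=0,\qquad\bar N_i\big(\bar\Phi_i-q_i^{-k-1}\alpha_i^{-1}\big)=0.\tag{6.5}$$

## 7. Proof of Theorem A

### The limit algebra

Let $A_i$ be the image of $O[G_F]$ in the endomorphisms of the direct sum of $Q_i$ and a fixed stable lattice in $R\oplus H^d_\Pi$. Apply the relation $P(\Phi)=0$ to $Y$ at the good places prime to $q_i$. With Chebotarev, this gives $P_g(g)=0$ in $A_i$ for all $g\in G_F$.

*The number of generators of the $O$-module $A_i$ is bounded independently of $i$.* To see this, let $\varpi$ be a uniformizer of $O$, and let $F_1$ be the field cut out by $R$ modulo $\varpi$. For $g\in G_{F_1}$ we have $(g-1)^r=0$ in $A_i/\varpi$. So the image of $G_{F_1}$ in $(A_i/\varpi)^\times$ is a finite group of exponent dividing $p^r$.

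This group is ramified at a bounded number of places. By class field theory it has a bounded number of generators. By Zelmanov's solution of the restricted Burnside problem [Ze], its order is bounded. This proves the claim.

The ultraproduct of the rings $A_i/p^m$ is therefore finite, and is isomorphic to $A_i/p^m$ for almost all $i$. The inverse limit over $m$ is a finite $O$-algebra $A$. Put
$$B=A[1/p],\qquad\Gamma=\prod_iG_F.$$
Then $\Gamma$ spans $B$, and $P_g(g)=0$ in $B$. Both $R$ and $H^d_\Pi$ are $B$-modules, on which $\Gamma$ acts through $\lim:\Gamma\to G_{F,S}$.

Write $\sigma=(\Phi_i)$, $\bar\sigma=(\bar\Phi_i)$, $t=(t_i)$ and $\bar t=(\bar t_i)$. Put $N=t-1$ and $\bar N=\bar t-1$. These lie in the radical of $B$, since $t$ and $\bar t$ act trivially on $R$. From (6.5) and $N\Phi=q\Phi N$ we get
$$(\sigma-\alpha)N=0,\qquad N(\sigma-1)=0,\qquad\bar N(\bar\sigma-\alpha^k)=0,\qquad(\bar\sigma-\alpha^{k+1})\bar N=0.\tag{7.1}$$

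### From extensions to Galois cohomology

Let $M'$ be an irreducible summand of $R$, and let
$$0\to E(1)\to\mathcal E\to M'\to0$$
be an extension of $B$-modules. Let $z:\Gamma\to M'^\vee(1)$ be its cocycle.

Choose an $A$-stable lattice in $\mathcal E$. Its reduction modulo $p^m$ is an $A_i$-module for almost all $i$. After scaling $z$, we obtain continuous cocycles $z_{i,m}$ of $G_F$, with values in a lattice of $M'^\vee(1)$ modulo $p^m$. For each $(g_i)\in\Gamma$ they satisfy
$$z((g_i))\equiv z_{i,m}(g_i)\pmod{p^m}\quad\text{for almost all }i.$$
They have the following two properties.

**(a)** *For almost all $i$, the cocycle $z_{i,m}$ is unramified outside $S\cup\{v_i\}$.*

Only $\bar v_i$ needs attention. On $\mathcal E$, the image of $\bar N$ lies in $E(1)$, where $\bar\sigma$ acts by $\alpha\ne\alpha^{k+1}$. By (7.1), $\bar N=0$ on $\mathcal E$.

**(b)** *For $w\in S$, the restriction $z_w$ of $z$ to the diagonal subgroup $G_{F_w}\subset\Gamma$ is continuous. It agrees modulo $p^m$ with $z_{i,m}$ for almost all $i$, and its class lies in $H^1_g$.*

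There are only finitely many continuous cocycles of $G_{F_w}$ in a given finite module. This gives the first two assertions.

For $w\mid p$, the left module $A_i$ embeds in a sum of copies of the module defining it. By Lemma 5.4, each reduction of our lattice is thus a subquotient of a lattice in a representation that is semistable over a fixed field, with Hodge numbers in a fixed interval. By Liu's theorem [Liu], $\mathcal E$ is semistable over that field. So $z_w\in H^1_g$.

### A ramified class

We check the two assumptions of Proposition 3.1(b).

For (1), let $M'$ be an auxiliary character. Then $\sigma\ne1$ on $M'$, so $N=0$ on $\mathcal E$ by (7.1). For almost all $i$, the cocycle $z_{i,m}$ therefore factors through $G_{F,S}$. There are finitely many such cocycles for each $m$. Hence $z$ is the pullback of a continuous cocycle of $G_{F,S}$, with class in $H^1_g(F,M'^\vee(1))$. This group vanishes:

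* for $M'=E(1)$, by finiteness of the class number;
* for $M'=E(j)$ with $j\ge2$, because its classes are everywhere locally trivial, and $H^2(G_{F,S},E(j))=0$ by Soulé [So], so that Poitou–Tate duality applies;
* for $M'=V'$, by Lemma 2.2(4).

So $\mathcal E$ splits.

For (2), take $M$ from Corollary 6.2. Suppose $Nb=0$. After scaling, we may assume that $b\in A$ and that $Nb=0$ in $A$. Write $b=\lim\tilde b_i$ with $\tilde b_i\in A_i$. For any $y_i\in Q_i$ we have $N_i\tilde b_iy_i\to0$. Proposition 6.1(1) gives $eb\lim\varphi_i(y_i)=0$. Thus $ebM=0$.

Proposition 3.1(b) now gives an extension with $M'=V$ on which $N\ne0$. Its cocycle gives a nonzero linear form $z(t):V\to E(1)$. By (7.1), the kernel of this form is the hyperplane $(\sigma-1)V$. By Lemma 2.3,
$$\langle z(t),\kappa(\sigma)\rangle\ne0.\tag{7.2}$$

### Reciprocity

Scale $\kappa$ to be integral, and fix $m$. For almost all $i$, consider
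$$z_{i,m}\cup\kappa\in H^2(F,O/p^m(1)).$$
Its local invariants sum to zero.

Outside $S\cup\{v_i\}$ both classes are unramified, so the invariant vanishes. At $w\in S$ it is the reduction of $\langle z_w,\kappa_w\rangle$, which is zero by (b) and Lemma 2.1. Hence the invariant at $v_i$ is zero too.

Since $\kappa$ is unramified at $v_i$, this invariant is a unit times $\langle z_{i,m}(t_i),\kappa(\Phi_i)\rangle$. Therefore $\langle z(t),\kappa(\sigma)\rangle\equiv0\pmod{p^m}$ for every $m$. This contradicts (7.2).

So $H^1_f(F,V)=0$, and Lemma 2.1 completes the proof of Theorem A. ∎

## 8. Applications

### Proof of Theorem B

The set of twists in question is stable under $V\mapsto V^\vee(1)$. So it suffices to verify the hypotheses of Theorem A over some CM field when $w=-k-1$ with $k\ge1$.

The exponents are
$$\tfrac12\big(\pm(\lambda_1+3)\pm(\lambda_2+2)\pm(\lambda_3+1)\big).$$
The least absolute value is $\frac12|\lambda_1-\lambda_2-\lambda_3|$. They are therefore distinct and satisfy (1.1).

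*(H1).* By [KS, Theorem A], the projective image is Zariski dense in $\mathrm{SO}_7$, in $G_2$, or in a principal $\mathrm{PGL}_2$. In the last two cases the spin representation has a repeated weight, which is excluded. So the group is $\mathrm{SO}_7$, and (H1) holds over every number field.

*(H2).* Let $\mathfrak z\oplus\mathfrak s$ be the Lie algebra of the image of $G_{\mathbf Q}$ on $V\oplus E(1)$, with $\mathfrak z$ central and $\mathfrak s$ semisimple. The algebra $\mathfrak s$ spans $\mathfrak{so}_7$ over $\overline{\mathbf Q}_p$. So it is simple, and is a form of $\mathfrak{so}_7$ over a finite extension of $\mathbf Q_p$.

The monodromy at $\ell$ is a regular nilpotent element of $\mathfrak s$ [KS]. Hence this form is quasi-split, and therefore split.

Some element of $\mathfrak z$ acts by $1$ on $E(1)$ and by $\frac{k+1}2$ on $V$. Add to it an element of a split Cartan subalgebra with coordinates $x_1,x_2,x_3\in\mathbf Q_p$ summing to $k+1$. The eigenvalues on $V$ are then the subset sums of the $x_i$. Choose the $x_i$ so that no nonempty subset sum is $0$ or $1$. The exponential of a small multiple satisfies (H2), and can be taken in any open subgroup.

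*Automorphy.* By [KS, Theorem C], which applies [BLGGT, Theorem A], $V$ becomes automorphic over a totally real Galois extension of $\mathbf Q$. Decomposition groups are solvable. By solvable descent [BLGGT, Lemma 2.2.2], $V$ is therefore automorphic over a totally real field $F_0$ having a completion equal to $\mathbf Q_\ell$.

We have $V\simeq V^\vee(k+1)\otimes\omega$, where $\omega$ is a Dirichlet character with $\omega(-1)=(-1)^{|\lambda|}$. Let $F$ be the compositum of $F_0$, the cyclic field cut out by $\omega$, and an imaginary quadratic field $K$. By solvable base change, $V|_{G_F}$ comes from a conjugate self-dual cuspidal $\pi$.

*(G) or (L).* If $\lambda_3>0$, the two largest exponents differ by $\lambda_3+1\ge2$. So (G) holds.

If $|\lambda|$ is even, then $\omega$ is even, and $F^+$ does not depend on $K$. It has a completion that is cyclic over $\mathbf Q_\ell$, and this contains at most one quadratic extension of $\mathbf Q_\ell$. Choose $K$ so that this place does not split in $F$.

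There the monodromy on $V$ has Jordan blocks of sizes $7$ and $1$. The parameter of $\pi$ thus has a unique irreducible constituent of dimension $7$, which must be conjugate self-dual. So (L) holds. ∎

### Proof of Corollary C

Let $V$ be a non-central critical Tate twist of $V_\Sigma$. Let $S$ contain $p$ and the ramified primes. For all but finitely many characters $\nu$ of $p$-power conductor, $H^2(\mathbf Q_w,V\otimes\nu)=0$ for every $w\in S$.

For such $\nu$, Poitou–Tate duality embeds the dual of $H^2(G_{\mathbf Q,S},V\otimes\nu)$ in $H^1_f(\mathbf Q,(V\otimes\nu)^\vee(1))$. This group is zero by Theorem B.

These $H^2$ groups are specializations of the Iwasawa $H^2$, and they meet every component of weight space. So the Iwasawa $H^2$ is torsion, which is the weak Leopoldt conjecture.

It follows that $H^2(G_{\mathbf Q,S},V_\Sigma(j))=0$ for all but finitely many $j$. For large $j$ we have $H^1_f=H^1$. Complex conjugation has trace zero on $V_\Sigma$, by the oddness statement in [KS, Theorem A]. The Euler characteristic formula then gives dimension $4$. ∎

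### Proof of Theorem D

Again assume that $V$ has weight $-k-1$ with $k\ge1$. By [NT2], $\mathrm{Sym}^mV_f$ is automorphic. Over a suitable abelian CM field, $V$ is conjugate self-dual up to the Tate twist by $k+1$.

The projective image is Zariski dense in $\mathrm{PGL}_2$, which gives (H1). The two largest exponents are positive and differ by at least $2$, which gives (G).

As above, the Lie algebra of the image contains an element acting by $1$ on $E(1)$ and with eigenvalues $(k+1)(1-i)/2$ on $V$, for $i=m,m-2,\dots,-m$. These are distinct integer multiples of $k+1$, and one of them is $0$. This gives (H2), and Theorem A applies. ∎
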